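\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\title[Frequent hypercyclicity without invariant subspaces]
{A frequently hypercyclic operator on Hilbert space without invariant subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an invertible operator $T$ on the real or complex separable Hilbert space which has no nontrivial closed invariant subspace and which preserves an ergodic probability measure with full support. Almost every vector is disjoint frequently hypercyclic for $\{T,T^2,\ldots,T^r\}$, for every $r$. In particular, frequently hypercyclic operators and ergodic operators on a complex Hilbert space need not have any eigenvalue.
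\end{abstract}

\maketitle

\section{Introduction}

An operator $T$ on a separable Banach space is called hypercyclic if some vector $x$ has a dense orbit. It is called frequently hypercyclic if $x$ can be chosen so that, for each nonempty open set $O$, the times $m$ with $T^mx\in O$ form a set of positive lower density. The second notion is due to Bayart and Grivaux \cite{BG06}. By Birkhoff's theorem it holds whenever $T$ is ergodic, that is, whenever $T$ preserves an ergodic probability measure with full support. A general reference is \cite{BMbook}.

Several properties lie between hypercyclicity and frequent hypercyclicity. For instance, if $T$ is frequently hypercyclic, then $T$ is weakly mixing ($T\oplus T$ is hypercyclic) and all the sums $T\oplus T^2\oplus\cdots\oplus T^r$ are hypercyclic. Cardeccia \cite{Car} showed that the latter property does not imply the former. He also proved that, for a finite set $J$, the disjoint hypercyclicity of $\{T^j:j\in J\}$ forces weak mixing exactly when $J\cup\{0\}$ is not a Sidon set. His examples, like those of \cite{BMnon}, descend from Read's operators without invariant subspaces \cite{Read}. We are interested in the opposite end of the scale, and in how much linear structure the strong dynamical properties impose on a Hilbert space operator.

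Since the work of Flytzanis \cite{Fly} and of Bayart and Grivaux \cite{BG06}, the ergodic theory of Hilbert space operators has been based on eigenvectors with unimodular eigenvalues. A sufficient supply of them produces an ergodic Gaussian measure. Conversely, every invariant measure with a finite second moment is carried by their closed span. On $c_0$ there is a frequently hypercyclic shift without unimodular eigenvalues \cite{BG07}. Reflexive spaces behave differently: there, every frequently hypercyclic operator has an invariant measure with full support \cite{GM}. Grivaux, Matheron and Menet \cite{GMM} constructed frequently hypercyclic operators on Hilbert space with only countably many unimodular eigenvalues, but the corresponding eigenvectors still span a dense subspace. To our knowledge the following problem has remained open; see \cite{GMM,GL} for discussions.

\medskip
\textbf{Question A.} Must a frequently hypercyclic operator on a complex Hilbert space have an eigenvalue? Must an ergodic operator have one? More generally, does every invariant probability measure other than $\delta_0$ force the existence of an eigenvalue?
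\medskip

One can ask for much less than an eigenvector.

\medskip
\textbf{Question B.} Must such an operator have a nontrivial closed invariant subspace?
\medskip

On nonreflexive Banach spaces, operators without invariant subspaces go back to Enflo \cite{Enf} and Read. On Hilbert space they are very recent. An operator without hyperinvariant subspaces was given in \cite{OAI}, and the first operator without invariant subspaces in \cite{Cla}; see also the exposition \cite{Bad}. Quasinilpotent examples, examples on $L^p$, and invariant convex sets are treated in \cite{QN,Lp,Conv}. As far as we know, none of these operators has been shown to preserve a nontrivial measure. An operator whose spectrum is a single point is never frequently hypercyclic \cite{Shk}.

In Theorem \ref{main} we answer Question B, and with it every part of Question A, in the negative. We construct an ergodic operator $T$ on Hilbert space without nontrivial closed invariant subspaces. Moreover, all finite families of distinct powers of $T$ are disjoint frequently hypercyclic.

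The operator is a limit of matrices of finite order, and the measure is a limit of periodic orbits. Invariant subspaces are excluded by repeatedly doubling the space and coupling the two copies. The difficulty is that the copies must have disjoint spectra, so that polynomials act on them independently, while their orbits must stay synchronized, so that the measure survives. We obtain both by allowing an orbit to make rare and very large excursions. These can cancel its Fourier coefficients at all the old eigenvalues, and yet they hardly change its distribution. The coupling uses the same device.

The proof of Theorem \ref{main} is self-contained, but some of its ingredients have predecessors. Slowly varying weighted shifts with sparse corrections come from \cite{Read,GR}, and cyclic blocks of this kind from \cite{Men,GMM}. A dyadic algebra of multipliers is used to split subspaces in \cite{OAI}. We have not compared our argument in detail with \cite{Cla,Bad}, and we claim no priority for the general strategy of coupling finite dimensional blocks.

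Section \ref{prel} introduces periodic systems and a quantitative form of cyclicity. In Section \ref{secmain} we state the main theorem and deduce it from two finite dimensional extension theorems, which are proved in Section \ref{secext}. Section \ref{seccons} contains consequences and an open question.

\section{Preliminaries}\label{prel}

The scalar field $\K$ is $\mathbb R$ or $\mathbb C$, and inner products are linear in the first variable. In the real case unitary means orthogonal, and the spectrum $\sigma(U)$ is that of the complexification. Polynomials and Laurent polynomials have coefficients in $\K$, and $\|p\|_\infty=\max\{|p(z)|:z\in\mathbb C,\ |z|=1\}$. All direct sums are orthogonal.

A vector $x$ is \emph{disjoint frequently hypercyclic} for $\{T,\ldots,T^r\}$ if, for all nonempty open sets $O_1,\ldots,O_r$, the set
\[
\{m\in\N: T^{jm}x\in O_j\text{ for }1\le j\le r\}
\]
has positive lower density. These vectors form a Borel set.

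For two periodic sequences $(y_m)$ and $(y'_m)$ in a Hilbert space, let $\rho((y_m),(y'_m))$ be the average of $\min\{1,\|y_m-y'_m\|\}$ over a common period.

\begin{definition}
A \emph{periodic system} is a triple $(V,U,x)$, where $V\ne\{0\}$ is a finite dimensional Hilbert space, $x\in V$, and $U$ is an operator on $V$ with $U^q=I$ for some $q\ge1$. Another periodic system $(V',U',x')$ is an \emph{$\eps$-extension} of it if $V$ is a subspace of $V'$ and
\[
\|U'-U\oplus R\|<\eps,\qquad \rho\big((U'^mx'),(U^mx)\big)<\eps
\]
for some unitary $R$ on $V'\ominus V$.
\end{definition}

We will also need a weaker relation. Let $\cQ$ be a finite set of Laurent polynomials with $\|p\|_\infty\le1$, and let $V\subseteq V'$. We call $(V',U',x')$ \emph{$(\cQ,\eta)$-close} to $(V,U,x)$ if $\rho((U'^mx'),(U^mx))<\eta$ and, for each $p\in\cQ$,
\[
\|p(U')|_V-p(U)\|<\eta,\qquad \|p(U')\|<\max\{1,\|p(U)\|\}+\eta .
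\]

A Laurent polynomial is Lipschitz on $\{A:\|A\|,\|A^{-1}\|\le c\}$, with a constant that does not depend on the underlying space. Hence, for fixed $U$ and $p$,
\begin{equation}\label{pert}
\|p(U')-p(U)\oplus p(R)\|\longrightarrow0\quad\text{as }\eps\to0,
\end{equation}
uniformly over all $\eps$-extensions. Since $\|p(R)\|\le\|p\|_\infty$, every $\eps$-extension is $(\cQ,\eta)$-close once $\eps$ is small enough.

The next lemma is classical interpolation with the Fej\'er kernel.

\begin{lemma}\label{interp}
Let numbers $d_\lambda$ with $|d_\lambda|\le1$ be given for the $N$-th roots of unity $\lambda$. If $\K=\mathbb R$, assume that $d_{\bar\lambda}=\overline{d_\lambda}$. Then there is a polynomial $p$ with $\|p\|_\infty\le1$ and $p(\lambda)=d_\lambda$ for all $\lambda$.
\end{lemma}

\begin{proof}
Put $\kappa(z)=\frac1N\sum_{|j|<N}(1-\frac{|j|}N)z^j$. On the unit circle, $\kappa(z)=N^{-2}|1+z+\cdots+z^{N-1}|^2$. So $\kappa\ge0$ there, $\kappa(1)=1$, and $\kappa$ vanishes at the other $N$-th roots of unity. Also $\sum_\lambda\kappa(z/\lambda)=1$. Take $p(z)=z^N\sum_\lambda d_\lambda\kappa(z/\lambda)$.
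\end{proof}

The following notion prevents an invariant subspace from passing near $e$ while being almost orthogonal to $f$.

\begin{definition}
Let $U$ be an operator of finite order on a finite dimensional Hilbert space $V$, let $e,f\in V$ be unit vectors and let $K>1$. A \emph{$K$-link from $e$ to $f$ for $U$} is a finite set $\cP$ of polynomials, containing $0$, such that $\|p\|_\infty\le1$ and $\|p(U)\|<K$ for all $p\in\cP$, and
\begin{equation}\label{link}
\max_{p\in\cP}\re\langle p(U)u,v\rangle+\|u-e\|^2+\|v-f\|^2>\tfrac14\qquad\text{for all }u,v\in V.
\end{equation}
\end{definition}

The zero polynomial takes care of all pairs outside the compact set
\begin{equation}\label{ball}
\{(u,v):\|u-e\|^2+\|v-f\|^2\le\tfrac14\}.
\end{equation}
By compactness, to obtain a link it is enough to find a suitable polynomial for each pair in this set separately. The point of the next two lemmas is that $K$ does not change.

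\begin{lemma}\label{stable}
Let $(V,U,x)$ be a periodic system and let $\cP$ be a $K$-link from $e$ to $f$ for $U$. If $\eps$ is small enough, then $\cP$ is a $K$-link from $e$ to $f$ for the operator $U'$ of every $\eps$-extension.
\end{lemma}

\begin{proof}
The left side of \eqref{link} is continuous and tends to infinity with $(u,v)$. So it is at least $\frac14+\gamma$ for some $\gamma>0$. The same lower bound holds for $U\oplus R$, because for $p\in\cP$ and $u',v'\in V'\ominus V$ we have
\[
\re\langle p(R)u',v'\rangle+\|u'\|^2+\|v'\|^2\ge0 .
\]
Moreover $\|p(U\oplus R)\|\le\max\{1,\|p(U)\|\}<K$. Only pairs with $\|u\|,\|v\|\le\frac32$ have to be tested, so the result follows from \eqref{pert}.
\end{proof}

\begin{lemma}\label{double}
For $i=1,2$, suppose that $U_i$ has a $K$-link from $e_i$ to $f_i$. If $\sigma(U_1)\cap\sigma(U_2)=\emptyset$, then $U_1\oplus U_2$ has a $K$-link from $e=(e_1,e_2)/\sqrt2$ to $f=(f_1,f_2)/\sqrt2$.
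\end{lemma}

\begin{proof}
Write $u=(u_1,u_2)/\sqrt2$ and $v=(v_1,v_2)/\sqrt2$. Let $p_i$ attain the maximum in \eqref{link} for $U_i$ and $(u_i,v_i)$. Lemma \ref{interp} gives $p$ with $\|p\|_\infty\le1$ that agrees with $p_i$ on $\sigma(U_i)$ for $i=1,2$. Operators of finite order are diagonalizable over $\mathbb C$, so $p(U_1\oplus U_2)=p_1(U_1)\oplus p_2(U_2)$. This operator has norm less than $K$. Finally,
\[
\re\langle p(U_1\oplus U_2)u,v\rangle+\|u-e\|^2+\|v-f\|^2
\]
is the average of the corresponding quantities for $U_1$ and $U_2$, and so it exceeds $\frac14$.
\end{proof}

\section{An ergodic operator without invariant subspaces}\label{secmain}

Our main result is the following.

\begin{theorem}\label{main}
Let $H$ be a real or complex separable infinite dimensional Hilbert space and let $0<\eps_0\le1$. There are an invertible operator $T$ on $H$ with $\|T\|,\|T^{-1}\|\le1+\eps_0$ and a Borel probability measure $\mu$ on $H$ such that:
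\begin{enumerate}
\item the only closed $T$-invariant subspaces are $\{0\}$ and $H$;
\item $\mu$ is $T$-invariant and ergodic, and it has full support;
\item $\mu$-almost every vector is disjoint frequently hypercyclic for $\{T,\ldots,T^r\}$, for every $r\ge1$.
\end{enumerate}
\end{theorem}

It rests on two extension theorems. The first replaces all the eigenvalues of a periodic system while almost preserving the orbit. The second couples two reducing subspaces.

\begin{theorem}\label{extA}
Let $(V,U,x)$ be a periodic system, $F\subseteq V$ a finite set, $r\ge1$ and $\eps>0$. There is an $\eps$-extension $(V',U',x')$ such that:
\begin{enumerate}
\item[(a)] $\sigma(U')\cap\sigma(U)=\emptyset$;
\item[(b)] $x'$ is a cyclic vector for $U'$;
\item[(c)] for every $s$ in a periodic subset of $\Z$ of density greater than $1-\eps$, and all $y_1,\ldots,y_r\in F$, there is $m\in\N$ with $\|U'^{\,s+jm}x'-y_j\|<\eps$ for $1\le j\le r$.
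\end{enumerate}
\end{theorem}

\begin{theorem}\label{extB}
Let $(V,U,x)$ be a periodic system with $V=V^+\oplus V^-$, where both summands are nonzero and $U$-invariant. Let $P^\pm$ denote the orthogonal projections onto $V^\pm$, and suppose that $P^+x$ is cyclic for $U|_{V^+}$. For every $\eps>0$ there is an $\eps$-extension $(V',U',x')$ with the following property. Whenever $u,v\in V'$ satisfy
\begin{equation}\label{uv}
\|u\|,\|v\|\le2,\qquad\|P^+u\|\ge\tfrac15,\qquad\|P^-v\|\ge\tfrac15,
\end{equation}
there is a polynomial $p$ with $\|p\|_\infty\le1$ and $\re\langle p(U')u,v\rangle\ge1$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{The induction.} We construct periodic systems $(V_n,U_n,x_n)$ with $V_0\subseteq V_1\subseteq\cdots$. We also construct finite lists $\cL_0\subseteq\cL_1\subseteq\cdots$ of triples $(e,f,K)$ and, for every triple in $\cL_n$, a $K$-link from $e$ to $f$ for $U_n$. Let $\cQ_n$ consist of $z$, $z^{-1}$ and all the polynomials in the links chosen at stages $0,\ldots,n$. Let $q_n$ be the order of $U_n$, and put
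\[
\eta_0=\frac{\eps_0}2,\qquad \eta_n=\min\Big\{\frac{\eta_{n-1}}2,\frac1{4n^3q_n}\Big\}.
\]
The $n$-th system will be $(\cQ_{n-1},\eta_{n-1})$-close to the preceding one.

Start with $(\K,I,1)$ and $\cL_0=\emptyset$. At stage $n\ge1$ choose $\eps\le2^{-n}$ so small that every $\eps$-extension of $(V_{n-1},U_{n-1},x_{n-1})$ is $(\cQ_{n-1},\eta_{n-1})$-close to it and retains the links chosen at stage $n-1$. This is possible by \eqref{pert} and Lemma \ref{stable}. There are three cases.

\emph{Case $n\equiv1\pmod3$.} Let $F_n$ be a finite $\frac1n$-net of the ball of radius $n$ in $V_{n-1}$. The $n$-th system is the extension given by Theorem \ref{extA} with $F=F_n$ and $r=n$. The list and the links are unchanged.

\emph{Case $n\equiv2\pmod3$.} By Theorem \ref{extA} there is an $\eps$-extension $(\tilde V,\tilde U,\tilde x)$ with $\sigma(\tilde U)\cap\sigma(U_{n-1})=\emptyset$. Put
\[
V_n=V_{n-1}\oplus\tilde V,\qquad U_n=U_{n-1}\oplus\tilde U,\qquad x_n=(x_{n-1},\tilde x)/\sqrt2 .
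\]
Call the two summands $V^+$ and $V^-$. From now on we regard $V_{n-1}$ as a subspace of $V_n$ through the \emph{diagonal} isometry $\Delta v=(v,v)/\sqrt2$. We have
\begin{align*}
p(U_n)\Delta v-\Delta p(U_{n-1})v&=\big(0,\,p(\tilde U)v-p(U_{n-1})v\big)/\sqrt2,\\
U_n^mx_n-\Delta U_{n-1}^mx_{n-1}&=\big(0,\,\tilde U^m\tilde x-U_{n-1}^mx_{n-1}\big)/\sqrt2,
\end{align*}
and $\|p(U_n)\|=\max\{\|p(U_{n-1})\|,\|p(\tilde U)\|\}$. So the required closeness holds. We keep the list, and Lemma \ref{double} provides a link for $U_n$ for each of its triples.

\emph{Case $n\equiv0\pmod3$.} Apply Theorem \ref{extB} to the decomposition $V_{n-1}=V^+\oplus V^-$ of the preceding stage. Its hypothesis holds because $x_{n-2}$ is cyclic for $U_{n-2}$. This gives the $n$-th system, for which we keep the old links.

Now let $e,f$ belong to a fixed finite $\frac15$-net of the unit sphere of $V_{n-2}$. Since $V_{n-2}$ is embedded diagonally, $\|P^+e\|=\|P^-f\|=1/\sqrt2$. As $1/\sqrt2-1/2>1/5$, every pair of vectors of $V_n$ in the set \eqref{ball} satisfies \eqref{uv}. By Theorem \ref{extB} and compactness, $U_n$ has a $K$-link from $e$ to $f$ for some $K$. Add all these triples $(e,f,K)$ to the list.

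\smallskip
\textbf{The operator.} The dimensions of the $V_n$ are unbounded, so we may identify the completion of $\bigcup_nV_n$ with $H$. Let $P_n$ be the orthogonal projection onto $V_n$. Note that $\sum_{k\ge n}\eta_k\le2\eta_n$. Since $z,z^{-1}\in\cQ_0$, the sequences $U_nP_n$ and $U_n^{-1}P_n$ are bounded by $1+\eps_0$ and converge on each $V_k$. Hence they converge strongly to an operator $T$ and to its inverse. It follows that $p(U_n)P_n\to p(T)$ strongly for every $p$, and that
\begin{equation}\label{limit}
\|p(T)|_{V_n}-p(U_n)\|\le2\eta_n,\quad \|p(T)\|\le\max\{1,\|p(U_n)\|\}+2\eta_n\quad(p\in\cQ_n).
\end{equation}

\smallskip
\textbf{Invariant subspaces.} Let $x,y\in H$ be unit vectors. By density of $\bigcup_nV_n$, some list contains a triple $(e,f,K)$ with $\|x-e\|,\|y-f\|\le\frac14$. For every large $n$ we apply \eqref{link} to the pair $(P_nx,P_ny)$. This gives a polynomial $p_n\in\cQ_n$ with
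\[
\|p_n(U_n)\|<K,\qquad\re\langle p_n(U_n)P_nx,P_ny\rangle>\tfrac18 .
\]
By \eqref{limit},
\[
\re\langle p_n(T)x,y\rangle\ge\tfrac18-2\eta_n-(K+1)\big(\|x-P_nx\|+\|y-P_ny\|\big).
\]
Since $K$ does not depend on $n$, the right side is eventually positive. So no nonzero vector is orthogonal to the orbit of $x$. This proves (1).

\smallskip
\textbf{The measure.} Let $\Omega=\varprojlim\Z/n!\Z$, with its Haar probability measure $\nu$. The integers are dense in this compact group, so $\omega\mapsto\omega+1$ is ergodic. The formula $\phi_n(\omega)=U_n^{\omega\bmod q_n}x_n$ defines a continuous map $\Omega\to H$, and
\[
\int\min\{1,\|\phi_{n+1}-\phi_n\|\}\,d\nu<\eta_n .
\]
Therefore $\phi_n$ converges almost everywhere to a measurable map $\phi$ with $\int\min\{1,\|\phi-\phi_n\|\}\,d\nu\le2\eta_n$. Passing to the limit in $\phi_n(\omega+1)=U_n\phi_n(\omega)$, we get $\phi(\omega+1)=T\phi(\omega)$ almost everywhere. Thus the image $\mu$ of $\nu$ under $\phi$ is $T$-invariant and ergodic.

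For $n\equiv1\pmod3$, let $A_n$ be the set of those $\omega$ such that for all $y_1,\ldots,y_n\in F_n$ there is $m\in\N$ with
\[
\|\phi_n(\omega+jm)-y_j\|<1/n\qquad(1\le j\le n).
\]
By Theorem \ref{extA}(c), $\nu(A_n)>1-2^{-n}$. Let $B_n=\{\|\phi-\phi_n\|\ge1/n\}$, so that $\nu(B_n)\le2n\eta_n$. By the Borel--Cantelli lemma and Birkhoff's theorem, almost every $\omega$ has the following properties:
\begin{itemize}
\item $\omega\in A_n$ for all large $n\equiv1\pmod3$;
\item $\{m\in\N:\omega+m\in B_n\}$ has density $\nu(B_n)$ for all $n$;
\item $T^m\phi(\omega)=\phi(\omega+m)$ for all $m\in\N$.
\end{itemize}

Fix such an $\omega$ and nonempty open sets $O_1,\ldots,O_r$. Take $n\ge r$, $n\equiv1\pmod 3$, so large that $\omega\in A_n$ and each $O_j$ contains a ball of radius $2/n$ centered at some $y_j\in F_n$. For all $m$ in a suitable residue class modulo $q_n$ we have $\|\phi_n(\omega+jm)-y_j\|<1/n$ for $1\le j\le r$. For such $m$ we get $T^{jm}\phi(\omega)\in O_j$ unless $\omega+jm\in B_n$. The set $\{m:\omega+jm\in B_n\}$ has upper density at most $j\nu(B_n)$. So the set of $m$ with $T^{jm}\phi(\omega)\in O_j$ for all $j\le r$ has lower density at least
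\[
\frac1{q_n}-r^2\nu(B_n)\ge\frac1{q_n}-2n^3\eta_n\ge\frac1{2q_n}.
\]
This proves (3). Finally, the support of $\mu$ is closed and $T$-invariant, and by (3) it contains a hypercyclic vector. Hence it equals $H$, which completes the proof of (2).
\end{proof}

\section{Extensions of periodic systems}\label{secext}

Theorems \ref{extA} and \ref{extB} come from one construction, in which $U'$ is a long cyclic shift with a suitable norm. We begin with a lemma that provides the patterns in Theorem \ref{extA}(c).

\begin{lemma}\label{color}
Let $F$ be a finite set, $y_0\in F$, $r\ge1$ and $0<\delta<1$. There are $h\ge1$ and an $h$-periodic map $\zeta:\Z\to F$, equal to $y_0$ outside a set of density at most $\delta$, with the following property. For all $s\in\Z$ and $y_1,\ldots,y_r\in F$ there is $1\le t\le h$ with $\zeta(s+jt)=y_j$ for $1\le j\le r$.
\end{lemma}

\begin{proof}
Let $h=r(r+1)n$ and $\theta=\delta/(2|F|)$. Choose $\zeta(1),\ldots,\zeta(h)$ independently, giving probability $\theta$ to each value other than $y_0$. By Markov's inequality, the density condition fails with probability at most $\frac12$.

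The $n$ sets $\{t,2t,\ldots,rt\}$ with $rn<t\le(r+1)n$ lie in $[1,h]$. They are pairwise disjoint, since the ratio of two such $t$ is less than $1+\frac1r$. Hence the second condition fails with probability at most $h|F|^r(1-\theta^r)^n$, which tends to $0$ as $n\to\infty$.
\end{proof}

\subsection*{The common construction}
Let $U^q=I$, $V=V^+\oplus V^-$ and $x^\pm=P^\pm x$. For Theorem \ref{extA} we put $V^+=\{0\}$ and $V^-=V$. For Theorem \ref{extB} we put $r=1$ and start from $F=\emptyset$. In both cases we enlarge $F$ to a finite $U$-invariant subset of $V^-$ that contains $x^-$ and an orthonormal basis $\mathcal B$ of $V^-$. The letter $C$ denotes constants that depend only on these data.

The parameters are chosen in the following order:
\begin{itemize}
\item a small $\delta>0$, with $25\,\delta\sqrt{\dim V^-}\le1$;
\item $h$ and $\zeta$ from Lemma \ref{color} with $y_0=x^-$, and $M=(h+1)/\delta$;
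\item a large multiple $l$ of $2q$, and $L=hl$;
\item a large multiple $N$ of $2L$, and $\tau=e^{-\sqrt N}$.
\end{itemize}
Once $l$ has been fixed large enough, the estimates below hold for all sufficiently large $N$.

Write $\Z_N=\Z/N\Z$. Let $E=\ell_2(\Z_N)$, with canonical basis $(g_j)$ and shift $Sg_j=g_{j+1}$. For $j\in\Z_N$ define
\[
\xi_j=\begin{cases}U^j\zeta(\lfloor j/l\rfloor)&\text{if }0\le j<L,\\ 0&\text{if }L\le j<N,\end{cases}
\qquad\quad w_j=Me^{-\delta\dist(j,D)},
\]
where $D=\{0,l,2l,\ldots,L\}$ and the distance is the cyclic one. In particular,
\begin{equation}\label{decay}
w_j\le Me^{\delta L}e^{-\delta\dist(j,N\Z)} .
\end{equation}
Define $W:E\to E$ and $\Phi:E\to V$ by
\[
Wg_j=w_jg_j,\qquad \Phi g_j=\tau U^jx^++\xi_j .
\]
We have $(\Phi S-U\Phi)g_j=\xi_{j+1}-U\xi_j$. This vector has norm at most $C$. It vanishes unless $j+1$ is one of the $h+1$ points of $D$, and in that case $w_j\ge M/e$. Also $e^{-\delta}\le w_{j+1}/w_j\le e^\delta$. Consequently
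\begin{equation}\label{almost}
\|(\Phi S-U\Phi)W^{-1}\|\le C\delta,\qquad\|WSW^{-1}-S\|\le2\delta .
\end{equation}

\smallskip
\textbf{A right inverse of $\Phi$.} The map $\zeta$ is onto. For $y\in\mathcal B$ choose $0\le i<h$ with $\zeta(i)=y$, and let $j(y)=il+l/2$. This is a multiple of $q$, so $\xi_{j(y)}=y$. Moreover $w_{j(y)}=Me^{-\delta l/2}$. The vectors $U^ix^+$ with $0\le i<\dim V^+$ form a basis of $V^+$, and $\dim V^+\le q$. Define a linear map $\iota:V\to E$ by
\[
\iota y=g_{j(y)}-g_{j(y)+N/2}\quad(y\in\mathcal B),\qquad
\iota(U^ix^+)=\tau^{-1}g_{N/2+i}\quad(0\le i<\dim V^+).
\]
Since $q$ divides $N/2$ and $\xi_j=0$ for $N/2\le j<N$, we have $\Phi\iota=I$. By \eqref{decay}, $\tau^{-1}w_j\to0$ as $N\to\infty$, uniformly for $N/2\le j\le N/2+L$. Taking first $l$ and then $N$ large, we obtain
\begin{equation}\label{small}
\|W\iota\|\le\delta,\qquad w_{j(y)}\le\delta\quad(y\in\mathcal B).
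\end{equation}

\smallskip
\textbf{The space and the operator.} For Theorem \ref{extB} let $E'=E$. For Theorem \ref{extA} let
\[
E'=\Big\{a\in E:\sum_{j\equiv i\ (\mathrm{mod}\ q)}a_j=0\text{ for every }i\Big\}.
\]
In both cases $E'$ is $S$-invariant and contains $\iota V$. The map
\[
\Psi:E\to V\oplus E,\qquad\Psi a=\big(\Phi a,\ Wa-W\iota\Phi a\big)
\]
is injective, and $\Psi\iota v=(v,0)$. Put $V'=\Psi E'$ and $U'\Psi a=\Psi Sa$. Then $U'^N=I$, and $V'=V\oplus Y$ for a subspace $Y$ of $E$.

Let $\Psi a=(v,b)\in V'$. Then $Wa=b+W\iota v$, so
\begin{equation}\label{Wa}
\|Wa-b\|\le\delta\|\Psi a\|,\qquad\|Wa\|\le2\|\Psi a\| .
\end{equation}
From \eqref{almost} we get $\|\Phi Sa-Uv\|\le C\delta\|\Psi a\|$ and $\|WSa-Sb\|\le C\delta\|\Psi a\|$. The first of these bounds and \eqref{small} give $\|W\iota\Phi Sa\|\le C\delta\|\Psi a\|$. Hence
\[
\|U'(v,b)-(Uv,Sb)\|\le C\delta\|(v,b)\| .
\]
In particular $\dist(Sb,Y)\le C\delta\|b\|$ for $b\in Y$. So the singular values of the compression of $S$ to $Y$ lie in $[1-C\delta,1]$. Its polar decomposition provides a unitary $R$ on $Y$ with
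\begin{equation}\label{near}
\|U'-U\oplus R\|\le C\delta .
\end{equation}

\smallskip
\textbf{The orbit.} Let
\[
c=\sum_{0\le i<N/L}g_{iL},\qquad x'=\Psi(c+\gamma g_0),
\]
where $\gamma=-N/L$ for Theorem \ref{extA} and $\gamma=\tau^{-1}$ for Theorem \ref{extB}. In both cases $c+\gamma g_0\in E'$, $|\gamma|\le e^{\sqrt N}$ and $\gamma\tau x^+=x^+$. The term $\gamma g_0$ is responsible for the excursions mentioned in the introduction.

Call $m\in\Z$ \emph{regular} if $\dist(m,l\Z)\ge\delta l$ and $\dist(m,N\Z)\ge\delta N$. For large $l$ and $N$, the other integers have density at most $5\delta$. Let $m$ be regular. Exactly one point of the support of $S^mc$ lies in $[0,L)$, and $\xi_m=0$ as soon as $\delta N\ge L$. Therefore
\[
\Phi S^m(c+\gamma g_0)=U^m\big(x^++\zeta(\lfloor m/l\rfloor)\big)+\tau\frac NLU^mx^+ .
\]
The last term tends to $0$ as $N\to\infty$. The points of the support of $S^mc$ are $L$ apart and at distance at least $\delta l$ from $D$, so
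\[
\|WS^mc\|\le Me^{-\delta^2l}\Big(1+2\sum_{k\ge0}e^{-\delta kL}\Big)\le\delta
\]
if $l$ is large, independently of $N$. By \eqref{decay}, $|\gamma|w_m\le Me^{\delta L+\sqrt N-\delta^2N}\le\delta$ if $N$ is large. Together with \eqref{small}, these estimates give
\begin{equation}\label{orbit}
\big\|U'^mx'-U^m\big(x^++\zeta(\lfloor m/l\rfloor)\big)\big\|\le C\delta\qquad\text{for every regular }m .
\end{equation}

Since $\zeta(\lfloor m/l\rfloor)=x^-$ outside a set of density at most $\delta$, it follows that $\rho((U'^mx'),(U^mx))\le C\delta$. In view of \eqref{near}, $(V',U',x')$ is an $\eps$-extension of $(V,U,x)$, provided that $\delta$ was chosen small enough.

\begin{proof}[Proof of Theorem \ref{extA}]
If $a\in E'$ and $S^qa=a$, then $a$ is constant on each residue class modulo $q$ and has sum zero there. So $a=0$. Thus $U'^q-I$ is invertible, which gives (a).

For (c), consider the integers $s$ with $\dist(s,l\Z)\ge\delta l$ and $\dist(s,N\Z)\ge\delta N+rL$. For large $l$ and $N$ they have density at least $1-5\delta$. Given such an $s$ and $y_1,\ldots,y_r\in F$, Lemma \ref{color} provides $1\le t\le h$ with
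\[
\zeta(\lfloor s/l\rfloor+jt)=U^{-s}y_j\qquad(1\le j\le r).
\]
Put $m=lt\le L$. Each $s+jm$ is regular and $U^{s+jm}=U^s$. By \eqref{orbit}, $\|U'^{\,s+jm}x'-y_j\|\le C\delta$. This gives (c) for small $\delta$.

Finally, $E'$ is an ideal of $\K[z]/(z^N-1)$, and all such ideals are principal. So $U'$ has a cyclic vector. Cyclicity is the nonvanishing of a determinant, hence cyclic vectors are dense in $V'$. By periodicity, the conditions obtained so far for $x'$ amount to finitely many strict inequalities. A small perturbation of $x'$ therefore gives (b) as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extB}]
Fix $\delta$, $\zeta$ and $l$ as above. We show that the extension has the required property for all large $N$. Suppose instead that for infinitely many $N$ there are $u,v\in V'$ which satisfy \eqref{uv} and admit no suitable polynomial. Write
\[
u=\Psi a,\qquad v=(v_0,v_1)\in V\oplus E .
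\]
Below, the constants implicit in $O(\cdot)$ are independent of $N$.

Let $b_j=\langle\Psi g_j,v\rangle$. With $\lambda$ running over the $N$-th roots of unity, write
\[
a_j=\sum_\lambda\alpha_\lambda\lambda^{-j},\qquad\hat b(\lambda)=\sum_{j\in\Z_N}b_j\lambda^{-j}.
\]
Since $(Sa)_j=a_{j-1}$, we have $\langle p(U')u,v\rangle=\sum_\lambda p(\lambda)\alpha_\lambda\hat b(\lambda)$. By Lemma \ref{interp}, some $p$ with $\|p\|_\infty\le1$ makes this sum equal to $\sum_\lambda|\alpha_\lambda\hat b(\lambda)|$. In the real case the symmetry required by the lemma holds because $a$ and $b$ are real. So our assumption implies
\begin{equation}\label{sum}
\sum_\lambda|\alpha_\lambda|\,|\hat b(\lambda)|<1 .
\end{equation}

\smallskip
\textbf{First step: $\hat b$ is very small only at a bounded number of points.} We have $b_j=\beta_j+O(\tau)$, where
\[
\beta_j=\langle\xi_j,v_0\rangle+\langle Wg_j-W\iota\xi_j,v_1\rangle .
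\]
By \eqref{decay}, $\beta_j=O(e^{-\delta|j|})$ for $-N/2\le j<N/2$. Since $\|P^-v\|\ge\frac15$, some $y\in\mathcal B$ satisfies $|\langle y,v_0\rangle|\ge1/(5\sqrt{\dim V^-})\ge5\delta$. Then \eqref{small} gives
\[
|\beta_{j(y)}|\ge5\delta-2\delta-2\delta=\delta .
\]
The index $j(y)$ lies in the fixed interval $[0,L)$. By Montel's theorem we may pass to a subsequence along which the functions
\[
\psi_N(z)=\sum_{-N/2\le j<N/2}\beta_jz^{-j}
\]
converge, locally uniformly on $\{e^{-\delta}<|z|<e^\delta\}$, to a holomorphic function $\psi$. One of its Laurent coefficients has modulus at least $\delta$, so $\psi\not\equiv0$.

Choose a smaller closed annulus, with the unit circle in its interior, on whose boundary $\psi$ does not vanish. Let $k$ be the number of zeros of $\psi$ in it, counted with multiplicity. By Hurwitz's theorem, for large $N$,
\[
\psi_N(z)=G_N(z)\prod_{i=1}^k(z-z_{i,N}),
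\]
where the points $z_{i,N}$ lie in this annulus and $G_N$ has no zeros there. On the boundary, $|G_N|\ge c_0$ for some $c_0>0$ independent of $N$. By the minimum modulus principle the same bound holds on the unit circle.

Let $\Lambda$ be the set of $N$-th roots of unity at distance less than $1/N$ from some $z_{i,N}$. Distinct roots are at least $4/N$ apart, so $|\Lambda|\le k$. Since $\hat b(\lambda)=\psi_N(\lambda)+O(N\tau)$ and $\tau=e^{-\sqrt N}$, for large $N$ we obtain
\begin{equation}\label{lower}
|\hat b(\lambda)|\ge\tfrac12c_0N^{-k}\qquad(\lambda\notin\Lambda).
\end{equation}

\smallskip
\textbf{Second step: $a$ is polynomially bounded.} By \eqref{sum} and \eqref{lower},
\[
\sum_{\lambda\notin\Lambda}|\alpha_\lambda|=O(N^k).
\]
Now let $\lambda_0\in\Lambda$, and consider the complex polynomial $Q(z)=\prod_{\lambda\in\Lambda\setminus\{\lambda_0\}}(z-\lambda)$. Then
\[
(Q(S)a)_0=Q(\lambda_0)\alpha_{\lambda_0}+\sum_{\lambda\notin\Lambda}Q(\lambda)\alpha_\lambda .
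\]
The left side is a combination of $a_0,a_{-1},\ldots,a_{1-k}$ with bounded coefficients. For these indices, \eqref{Wa} gives $|a_j|\le4/w_j\le4e^{\delta k}/M$. So the left side is $O(1)$. Moreover $|Q|\le2^k$ on the unit circle and $|Q(\lambda_0)|\ge N^{-k}$. Hence $\alpha_{\lambda_0}=O(N^{2k})$.

We conclude that $\max_j|a_j|=O(N^{2k})$. But then
\[
\|P^+u\|=\tau\Big\|\sum_{j\in\Z_N}a_jU^jx^+\Big\|=O\big(N^{2k+1}e^{-\sqrt N}\big)\longrightarrow0,
\]
which contradicts \eqref{uv}.
\end{proof}

\section{Eigenvalues, recurrence and direct sums of powers}\label{seccons}

We now return to Question A. Recall that a vector is frequently recurrent if its return times to each of its neighborhoods have positive lower density, and uniformly recurrent if they have bounded gaps. We use two facts from \cite{GL}. For an operator on a separable complex Hilbert space, the closed span of the eigenvectors with unimodular eigenvalues contains every uniformly recurrent vector. It also contains the support of every invariant probability measure with a finite second moment.

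\begin{corollary}
There is an ergodic, and hence frequently hypercyclic, operator $T$ on the complex space $\ell_2$ such that:
\begin{enumerate}
\item $T$ has no eigenvalues;
\item every $T$-invariant probability measure other than $\delta_0$ has an infinite second moment, and in particular is not Gaussian;
\item the frequently recurrent vectors are dense, but $0$ is the only uniformly recurrent vector.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $T$ from Theorem \ref{main}. An eigenvector would span a closed invariant subspace, so (1) holds. Frequently hypercyclic vectors are frequently recurrent, and they are dense. The remaining assertions follow from (1) and the two facts above.
\end{proof}

The operator also has strong forms of the product properties studied in \cite{Car}. An operator $A$ is syndetically transitive if $\{m:A^m(O)\cap O'\ne\emptyset\}$ has bounded gaps for all nonempty open sets $O,O'$. Frequently hypercyclic operators have this property, and the direct sum of a syndetically transitive operator and a weakly mixing operator is weakly mixing \cite[Section 5]{Car}. So Theorem \ref{main}(3) gives the following.

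\begin{corollary}
There is an operator $T$ on $\ell_2$ without nontrivial closed invariant subspaces such that $T\oplus T^2\oplus\cdots\oplus T^r$ is frequently hypercyclic for every $r$. Consequently, $T\oplus T^2\oplus\cdots\oplus T^r\oplus A$ is weakly mixing for every $r$ and every weakly mixing operator $A$.
\end{corollary}

For our operator every nonzero vector is cyclic and almost every vector is hypercyclic. We do not know whether the exceptional set can be removed.

\medskip
\textbf{Question.} Is there a frequently hypercyclic operator on Hilbert space for which every nonzero vector is hypercyclic?

\begin{remark}
In \cite{GR}, cyclic vectors are made hypercyclic by arranging that all sufficiently small polynomials in $T$ are strong limits of powers of $T$. That method cannot be added to our construction. By dominated convergence, a strong limit of powers of $T$ preserves every $T$-invariant probability measure, whereas the zero operator preserves only $\delta_0$.
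\end{remark}

\end{document}
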